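\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator\rmO{O}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dist{dist}

\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}} \def\bR{{\mathbf{R}}}
\def\cO{{\mathcal{O}}} \def\cP{{\mathcal{P}}} \def\rJ{{\rm J}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Rational surfaces and Salem numbers]{Automorphisms of rational surfaces \\ and Salem numbers of arbitrary degree}
\author{Claude}
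\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every degree, almost all Salem numbers are dynamical degrees of automorphisms of complex projective rational surfaces. The proof rests on a general criterion, in terms of self-adjoint operators on positive definite lattices, for a Salem number to be the spectral radius of an element of a Weyl group of type $E_N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result}

Let $f$ be an automorphism of a compact K\"ahler surface $X$. Its \emph{dynamical degree} $\lambda(f)$ is the spectral radius of $f^\ast$ on ${\rm H}^2(X,\bR)$, and $\log\lambda(f)$ is its topological entropy. If $\lambda(f)$ is neither $1$ nor a quadratic unit, then it is a \emph{Salem number}: an algebraic integer $\lambda>1$ of even degree $d=2n\geq 4$ whose other conjugates are $1/\lambda$ and
\[
 e^{\pm i\theta_1},\ldots,e^{\pm i\theta_{n-1}},\qquad 0<\theta_1<\cdots<\theta_{n-1}<\pi .
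\]
We write $\theta(\lambda)=(\theta_1,\ldots,\theta_{n-1})$. This paper is concerned with the converse problem: which Salem numbers are dynamical degrees?

For non-projective K3 surfaces the answer is known. Confirming a speculation of Gross and McMullen \cite{GM}, Bayer-Fluckiger and Taelman \cite{BT} settled degree $22$, and Bayer-Fluckiger \cite{Bayer} and Takada \cite{Takada20,Takada} extended their method to the lower degrees. Less is known for projective surfaces. The abelian case is due to Reschke \cite{Reschke}, McMullen \cite{McMullen16} realized several small Salem numbers on projective K3 surfaces, and Brandhorst \cite{Brandhorst} determined the Salem numbers of which some \emph{power} is realized on a K3 or Enriques surface.

All these results concern degrees $d\leq 22$. By a theorem of Cantat \cite{Cantat}, larger degrees can only occur on rational surfaces. Infinite families of examples were constructed by Bedford and Kim \cite{BK}, McMullen \cite{McMullen07} and Diller \cite{Diller}, and Uehara \cite{Uehara} showed that the dynamical degrees of automorphisms of rational surfaces are exactly the spectral radii in the Weyl groups $W_N$ of type $E_N$. This leaves open which Salem numbers are such spectral radii. Not all of them are. Blanc and Cantat \cite{BC} proved that the dynamical degrees form a well-ordered set, and hence that some interval to the right of the golden ratio contains infinitely many Salem numbers and no dynamical degree.

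Our main result says that once the degree is fixed, exceptions are rare. Let $U_d$ be the set of tuples $0<\theta_1<\cdots<\theta_{n-1}<\pi$ for which there is a power of two $D\geq d^2$ with
\begin{equation}\label{eq:signs}
 (-1)^j\cos(\theta_j)\cos(D\theta_j)>0\qquad (j=1,\ldots,n-1).
\end{equation}
This is an open set of full measure.

\begin{bigthm}\label{thm:A}
Let $d\geq 4$ be even. Among the Salem numbers $\lambda\leq x$ of degree $d$, the proportion of those that are the dynamical degree of an automorphism of a smooth complex projective rational surface tends to $1$ as $x\to\infty$.

More precisely, for every compact $C\subset U_d$, all but finitely many Salem numbers $\lambda$ of degree $d$ with $\theta(\lambda)\in C$ are such dynamical degrees.
\end{bigthm}

In particular, almost every Salem number of any given degree is the exponential of the entropy of an automorphism of a projective surface. There is no need to pass to a power, and in contrast with \cite{GM,BT} there is no arithmetic condition on the minimal polynomial. We do not know whether the number of exceptions of a given degree is finite.

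\subsection{Strategy of proof}

By Uehara's theorem, we have to construct an element of some $W_N\subset\rmO(\bZ^{1,N})$ with spectral radius $\lambda$. Local-global methods as in \cite{BT} produce isometries of unimodular lattices. They do not apply directly here, because for large $N$ the group $W_N$ has infinite index in the stabilizer of the canonical class.

We look for a product of two involutions, each of which is a product of reflections in mutually orthogonal roots. Let $B$ be the matrix of inner products between the two systems of roots. As for bipartite Coxeter elements \cite{ACampo}, the product has spectral radius $\lambda$ as soon as $\tau+2$ is an eigenvalue of $BB^t$, where $\tau=\lambda+1/\lambda$. All other eigenvalues of $BB^t$ necessarily lie in $[0,4]$. The problem thus has two parts. We must find an integral symmetric matrix $Q$ with such a spectrum, and we must realize $Q$ by roots of $W_N$.

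Every totally real algebraic integer is an eigenvalue of an integral symmetric matrix \cite{Estes}, but here $\tau$ has to be a simple eigenvalue, and the other eigenvalues have to be small. We twist the trace form of $\bZ[\tau]$ by a Chebyshev polynomial, which under condition \eqref{eq:signs} makes it positive definite, and glue the result to a lattice over a real cyclotomic field. The complement is obtained from local data, in the spirit of \cite{BT}. We then use a non-divergence theorem to move to a lattice without short vectors in the same genus, and embed that lattice in $\bZ^r$. Twisting and gluing, and the use of twists to remove short vectors, are familiar from K3 surfaces \cite{McMullen16,Brandhorst}. For the second part we construct long products of de Jonqui\`eres transformations.

\subsection{A criterion for spectral radii in Weyl groups}

The second part does not use the origin of the lattice. It leads to the following general statement.

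\begin{bigthm}\label{thm:B}
For all $m\geq1$ and $\eta,c>0$ there is a $\tau_0>2$ with the following property. Let $\Lambda$ be a positive definite integral lattice of rank $m$, and let $M$ be a self-adjoint endomorphism of $\bR\otimes\Lambda$ such that
\begin{enumerate}
\item $M\Lambda^\vee\subset\Lambda$,
\item one eigenvalue $\tau$ of $M$ is at least $\tau_0$, and the other $m-1$ lie in $[-2+\eta,2-\eta]$,
\item every non-zero vector of $\Lambda$ has length at least $\tau^c$.
\end{enumerate}
Then the number $\lambda>1$ with $\lambda+1/\lambda=\tau$ is the spectral radius of a product of two involutions in $W_N$, for some $N$.
\end{bigthm}

The main difficulty is that $Q$ has to be obtained exactly. A de Jonqui\`eres transformation leaves behind many exceptional classes having the same inner products with the first system of roots. We use these as the digits of a number system, which allows us to steer later transformations towards prescribed integral vectors (\S~\ref{sec:positions}). Together with a quantitative theorem on sums of squares (\S~\ref{sec:squares}), this realizes matrices with one large eigenvalue and all others close to $0$. A second, approximate construction then moves the small eigenvalues to arbitrary places in the interval $(0,4)$. Theorem~\ref{thm:B} is proved in \S~\ref{sec:attainable}. The lattices to which we apply it are constructed in \S~\ref{sec:lattices}, and Theorem~\ref{thm:A} is deduced in \S~\ref{sec:proof}.

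\section{Conventions}

For a free $\bZ$-module $\Gamma$ of finite rank, $\Sym\Gamma$ is the group of symmetric tensors in $\Gamma\otimes\Gamma$. We identify $\Sym\bZ^r$ with the integral symmetric matrices, so that $x^{\otimes2}=xx^t$. Symmetric tensors on a Euclidean space are identified with self-adjoint operators.

For a lattice $\Gamma$ in a Euclidean space, $\min\Gamma$ is the least length of a non-zero vector and $\det\Gamma$ is the Gram determinant. We call $\Gamma$ \emph{$\delta$-fine} if its vectors of length at most $\delta$ span the space. The least such $\delta$, the covering radius of $\Gamma$, and $1/\min\Gamma^\vee$ agree up to factors depending only on the rank.

The notations $O$, $\ll$ and $\asymp$ have their usual meaning. Implied constants may depend on all data that have been fixed.

\section{Positions and de Jonqui\`eres moves}\label{sec:positions}

\subsection{Attainable tensors}

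Let $\bZ^{1,N}$ be the lattice with orthogonal basis $e_0,\ldots,e_N$, where $(e_0,e_0)=1$ and $(e_a,e_a)=-1$ for $a\geq1$. The group $W_N$ is generated by the reflections $x\mapsto x+(x,\alpha)\alpha$ in the vectors $\alpha=e_0-e_1-e_2-e_3$ and $\alpha=e_a-e_{a+1}$ with $a\geq1$.

\begin{theorem}[Uehara \cite{Uehara}]\label{thm:uehara}
The spectral radius of any element of any $W_N$ is the dynamical degree of an automorphism of a smooth complex projective rational surface.\qed
\end{theorem}

The following definition records how the image of a basis of $\bZ^{1,N}$ in an abelian group changes under $W_N$. The same rules govern the action of Cremona transformations on points of a cubic curve, as in \cite{McMullen07,Diller,Uehara}.

\begin{definition}
Let $\Gamma$ be a free $\bZ$-module of finite rank. A \emph{position} $(F;A)$ in $\Gamma$ consists of an element $F\in\Gamma$, the \emph{leader}, and a finite family $A$ of elements of $\Gamma$, the \emph{points}. Repetitions are allowed. A \emph{move} is one of the following operations.
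\begin{enumerate}
\item Adjoin the point $0$, or delete a point.
\item Choose an integer $k\geq2$ and a subfamily $I\subset A$ with $|I|\leq 2k-2$. Replace every $x\in I$ by $F-x$, adjoin $2k-2-|I|$ copies of $F$ to the points, and take $kF-\sum_{x\in I}x$ as the new leader. We denote this move by $\rJ(k,I)$.
\end{enumerate}
A tensor $Q\in\Sym\Gamma$ is \emph{attainable} from $(F;A)$ if some sequence of moves leads to a position with points $x_1,x_1',\ldots,x_s,x_s'$ such that $Q=\sum_j(x_j-x_j')^{\otimes2}$.
\end{definition}

A homomorphism $\Gamma\to\Gamma'$ takes moves to moves, and hence preserves attainability. We may also \emph{set aside} points: a point that is not used in the subsequent moves is still available at the end.

Let $\varepsilon_1,\ldots,\varepsilon_r$ be the standard basis of $\bZ^r$, and let $\cP_r$ be the position $(0;\pm\varepsilon_1,\ldots,\pm\varepsilon_r)$, with $2r$ points.

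\begin{proposition}\label{prop:weyl}
Let $\lambda>1$. If $Q\in\Sym\bZ^r$ is attainable from $\cP_r$ and has the eigenvalue $T=\lambda+1/\lambda+2$, then $\lambda$ is the spectral radius of a product of two involutions in some $W_N$.
\end{proposition}

\begin{proof}
Take $N$ large, put $\alpha_i=e_{2i-1}-e_{2i}$ for $1\leq i\leq r$, and define $\varphi\colon\bZ^{1,N}\to\bZ^r$ by $\varphi(x)=\sum_i(x,\alpha_i)\varepsilon_i$. We claim that for every position in the given sequence there is a $W_N$-translate $(h,p_1,\ldots,p_N)$ of the standard basis such that the leader is $\varphi(h)$ and the points form a subfamily of $(\varphi(p_a))_a$. For $\cP_r$ the standard basis will do. Since $N$ is large, there will always be unused indices $a$ with $\varphi(p_a)=0$.

To carry out $\rJ(k,I)$, complete $I$ by unused indices to a set of $2k-2$ indices, divide this set into pairs $\{a,b\}$, and pick one more unused index $\ast$. The $k-1$ vectors $h-p_\ast-p_a-p_b$ are mutually orthogonal, and their reflections lie in $W_N$. The product of these reflections maps
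\[
 h\mapsto kh-(k-1)p_\ast-\sum_{\{a,b\}}(p_a+p_b),\quad p_b\mapsto h-p_\ast-p_a,\quad p_a\mapsto h-p_\ast-p_b,
\]
and fixes the basis vectors not involved. Applying $\varphi$ proves the claim.

From the final position we obtain mutually orthogonal vectors $\beta_1,\ldots,\beta_s$ of the form $p_a-p_b$ with $Q=\sum_j\varphi(\beta_j)^{\otimes2}$. Thus $Q=BB^t$, where $B_{ij}=(\alpha_i,\beta_j)$. Let $\sigma$ and $\sigma'$ in $W_N$ be the products of the reflections in the $\alpha_i$ and in the $\beta_j$, respectively. Choose $u\neq0$ with $Qu=Tu$, and put $\alpha=\sum u_i\alpha_i\neq0$ and $\beta=\sum(B^tu)_j\beta_j$. Then
\[
 \sigma\alpha=-\alpha,\quad \sigma\beta=\beta+T\alpha,\quad \sigma'\alpha=\alpha+\beta,\quad\sigma'\beta=-\beta .
\]
It follows that $w=\sigma\sigma'$ satisfies $w^2-(T-2)w+1=0$ on the span of $\alpha$ and $\beta$. So $\lambda$ or $1/\lambda$ is an eigenvalue of $w$, and since $w$ is an isometry, both are. An isometry of a form of signature $(1,N)$ has at most one eigenvalue outside the unit circle.
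\end{proof}

\subsection{Steering}

In this subsection $\Gamma$ is a Euclidean lattice with an orthonormal basis.

\begin{definition}
Let $\rho\geq0$ and $\nu\geq\max(2,\rho)$. A position $(F;A)$ with $F\neq0$ is \emph{$(\rho,\nu)$-complete} if
\begin{enumerate}
\item $|A|\leq\nu$ and $\sum_{x\in A}|x|\leq\nu|F|$,
\item every $z\in\Gamma$ with $\dist(z,\bR F)\leq\rho$ is congruent modulo $\bZ F$ to the sum of a subfamily of $A$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:steering}
Let $(F;A)$ be $(\rho,\nu)$-complete and let $y\in\Gamma$ satisfy $(y,F)>0$. Put $\kappa=\dist(y,\bR F)$ and $\nu'=\nu+\lceil\log_2|y|\rceil$, and assume that $\kappa\leq\rho$ and $|y|\geq20\nu'|F|$. Then one can move to a $(\rho-\kappa,43\nu')$-complete position with leader $y$, while setting aside a copy of $F$.
\end{lemma}

\begin{proof}
Choose $j\geq1$ such that $G=2^jF$ satisfies $10\nu'|G|\leq|y|<20\nu'|G|$. The move $\rJ(2,\emptyset)$ doubles the leader and creates two copies of the old one. Apply it $j$ times, set aside one copy of $F$, and keep one copy of each of $F,2F,\ldots,2^{j-1}F$. By binary expansion, the resulting position $(G;A')$ is $(\rho,\nu')$-complete.

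Applying completeness to $-y$, we find $k\in\bZ$ and $I\subset A'$ with $y=kG-\sum_{x\in I}x$. The sum has length at most $\nu'|G|$, and the component of $y$ along $G$ is at least $|y|-\kappa\geq9\nu'|G|$. Hence $k$ is positive, and comparing lengths gives $9\nu'\leq k\leq21\nu'$. So the move $\rJ(k,I)$ is allowed, and it makes $y$ the leader. The new position has at most $\nu'+2k\leq43\nu'$ points, of total length at most $(\nu'+2k)|G|\leq43\nu'|y|$.

Now let $z\in\Gamma$ with $\dist(z,\bR y)\leq\rho-\kappa$. After changing $z$ by a multiple of $y$, we have $z-y=sy+z'$ with $|s|\leq1/2$ and $|z'|\leq\rho-\kappa$. Then $z-y$ is within $\rho$ of $\bR G$, so that $z-y=\sum_{x\in I'}x+aG$ for some $I'\subset A'$ and $a\in\bZ$. Since $|y|\leq(k+\nu')|G|$ and $\rho\leq\nu'|G|$, we have $|a|\leq(k+5\nu')/2$. Now
\[
 z=\sum_{x\in I'\setminus I}x+\sum_{x\in I\setminus I'}(G-x)+a'G,\qquad a'=k+a-|I\setminus I'|,
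\]
and the inequalities $k\geq9\nu'$ and $\nu'\geq2$ give
\[
 0\leq\frac{k-7\nu'}2\leq a'\leq\frac{3k+5\nu'}2\leq2k-2-|I| .
\]
Thus $z$ is the sum of a subfamily of the new points.
\end{proof}

The next lemma provides a complete position to start from. Let $f_0,\ldots,f_r$ be the standard basis of $\bZ^{r+1}$, put $K=r+4$, and define a second basis by
\[
 F_0=f_0,\qquad F_i=KF_{i-1}-f_i\quad(1\leq i\leq r).
\]

\begin{lemma}\label{lemma:start}
Give $\bZ^{r+1}$ the inner product for which $F_0,\ldots,F_r$ is orthonormal. From $(f_0;f_1,\ldots,f_r)$ one can move to an $(r+2,\nu)$-complete position with leader $F_r$, where $\nu$ depends only on $r$.
\end{lemma}

\begin{proof}
Apply $\rJ(K,\{f_i\})$ for $i=1,\ldots,r$. For each $0\leq i<r$ this produces $2K-3$ copies of $F_i$ and the point $F_i-f_{i+1}=F_{i+1}-(K-1)F_i$. We must represent $\sum_{i<r}a_iF_i$ modulo $\bZ F_r$, where $|a_i|\leq K-2$. Treat the indices in increasing order. If $a_i\geq0$, use $a_i$ copies of $F_i$. If $-(K-1)\leq a_i<0$, use the point $F_{i+1}-(K-1)F_i$ together with $a_i+K-1$ copies of $F_i$, and lower $a_{i+1}$ by one.
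\end{proof}

\section{An intermezzo on sums of squares}\label{sec:squares}

We need to write quadratic forms as sums of squares of integral linear forms, close to a prescribed real solution. Representation theorems with approximation conditions are due to J\"ochner and Kitaoka \cite{JK} and to Hsia and J\"ochner \cite{HJ}. We require a polynomial error term, and therefore include a proof.

\begin{proposition}\label{prop:squares}
For every $m$ there are $r=r(m)>m$ and $a>0$ such that the following holds for all sufficiently small $\delta$. Let $\Gamma$ be a $\delta$-fine lattice in an $m$-dimensional Euclidean space $V$, and assume that $\Gamma^\vee$ is integral. If $y_1,\ldots,y_r\in V$ satisfy $\sum y_i^{\otimes2}=1$, then there are $x_1,\ldots,x_r\in\Gamma$ with $\sum x_i^{\otimes2}=1$ and $|x_i-y_i|\leq\delta^a$.
\end{proposition}

Note that $\Gamma^\vee$ is integral if and only if the identity tensor $1$ lies in $\Sym\Gamma$. The proof combines two known results.

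\begin{theorem}[Hsia--Kitaoka--Kneser \cite{HKK}]\label{thm:HKK}
For every $m$ there is an $r_1>m+1$ such that every positive definite integral lattice of rank $m$ and sufficiently large minimum embeds isometrically in the standard lattice $\bZ^{r_1}$.\qed
\end{theorem}

Here we use that the local conditions of \cite{HKK} hold automatically for large $r_1$.

\begin{lemma}\label{lemma:LPS}
For every $r_1\geq3$ there is a constant $b$ such that for $p\in\{5,13\}$ and $0<\gamma<1/2$ there exists a power $q\leq\gamma^{-b}$ of $p$ for which the orthogonal matrices with entries in $q^{-1}\bZ$ are $\gamma$-dense in $\rmO(r_1)$.
\end{lemma}

\begin{proof}
Lubotzky, Phillips and Sarnak \cite{LPS} give $p+1$ rotations of $\bR^3$ with entries in $p^{-1}\bZ$ whose averaging operator has norm at most $2\sqrt p/(p+1)<1$ on the functions of mean zero in $L^2(S^2)$. The same bound holds for $L^2(\SO(3))$, since every irreducible representation of $\SO(3)$ occurs in $L^2(S^2)$. Applying it to indicator functions of balls of radius $\gamma$ shows that the words of some length $O(\log(1/\gamma))$ in these rotations are $2\gamma$-dense in $\SO(3)$. Finally, every element of $\rmO(r_1)$ is the product of a diagonal sign matrix and of at most $r_1^2$ rotations in coordinate planes.
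\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squares}]
Take $r=2r_1$, define $\gamma$ by $\delta=\gamma^{2b+1}$, and let $q_1$ and $q_2$ be the powers of $5$ and $13$ given by Lemma~\ref{lemma:LPS}. The two halves of the family $(y_i)$ are the columns of two maps $Y_1,Y_2\colon\bR^{r_1}\to V$. The operators $A_j=Y_jY_j^\ast$ are positive semi-definite, with sum $1$.

Consider the equation $q_1^2P_1+q_2^2P_2=1$ in $\Sym\Gamma$. Since $q_1$ and $q_2$ are coprime, the possible $P_1$ form a coset of $q_2^2\Sym\Gamma$. The lattice $\Sym\Gamma$ is $O(\delta^2)$-fine and $q_1^2q_2^2\delta^2\leq\gamma^2$, so there is a solution with
\[
 q_j^2P_j=(1-2\gamma)A_j+\gamma+O(\gamma^2)\qquad(j=1,2).
\]
As a quadratic form on $\Gamma^\vee$, the tensor $P_j$ is integral, and its values on non-zero vectors are at least $\gamma/(2q_j^2\delta^2)\geq1/(2\gamma)$. By Theorem~\ref{thm:HKK} we have $P_j=Z_jZ_j^\ast$ for a map $Z_j\colon\bR^{r_1}\to V$ with columns in $\Gamma$.

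Polar decomposition and the inequality $\|A^{1/2}-A'^{1/2}\|\leq\|A-A'\|^{1/2}$ give an $O_j\in\rmO(r_1)$ with $q_jZ_jO_j=Y_j+O(\gamma^{1/2})$. Since $\|q_jZ_j\|\leq1$, Lemma~\ref{lemma:LPS} allows us to assume that $q_jO_j$ is integral. Then $X_j=q_jZ_jO_j$ has columns in $\Gamma$, and $X_1X_1^\ast+X_2X_2^\ast=1$. The columns of $X_1$ and $X_2$ are the required vectors.
\end{proof}

\section{Attainable matrices with one large eigenvalue}\label{sec:attainable}

In this section $T$ is a real parameter, sufficiently large in terms of the fixed data and of the constants implied in the hypotheses. We put
\[
 L=\lceil(\log T)^2\rceil .
\]
A number, vector or matrix is \emph{moderate} if it is $O(L^a)$ for some constant $a$, and \emph{negligible} if it is $O(T^{-a})$ for some constant $a>0$. The product of a moderate and a negligible quantity is negligible.

\subsection{Remaining eigenvalues close to zero}

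\begin{proposition}\label{prop:fine}
Fix $r\geq2$ and $0<c\leq1/10$. There is a unit vector $v=(v_0,\ldots,v_r)\in\bR^{r+1}$, depending only on $r$, $c$ and $T$ and satisfying $|v_i|\leq v_0$, with the following property.

Let $F,b_1,\ldots,b_r\in\bZ^r$ be moderate, with $b_1,\ldots,b_r$ a basis of $\bZ^r$. Define $\pi\colon\bZ^{r+1}\to\bZ^r$ by $\pi f_0=F$ and $\pi f_i=b_i$. Assume that $Q\in\Sym\bZ^r$ can be written as $\pi(uu^t+S)\pi^t$, where
\begin{enumerate}
\item $u\in\bR^{r+1}$ satisfies $T^{1/3}\ll|u|\ll T$ and $u/|u|=v+O(T^{-c})$,
\item $S$ is a real symmetric matrix whose eigenvalues are positive and $\asymp L^{-4}$.
\end{enumerate}
Then $Q$ is attainable from $(F;b_1,\ldots,b_r)$.
\end{proposition}

\begin{proof}
\emph{The direction $v$.} Let $H=\lfloor T^{c/(r+1)}\rfloor$. With $F_0,\ldots,F_r$ as in Lemma~\ref{lemma:start}, put
\[
 y_0=F_r,\qquad y_i=Hy_{i-1}+F_{i-1}\quad(1\leq i\leq r),\qquad v=y_r/|y_r| .
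\]
The direction of $y_r$ tends to that of $F_r=K^rf_0-\sum_{i\geq1}K^{r-i}f_i$, so that $|v_i|\leq v_0$.

In the basis $F_r,F_0,\ldots,F_{r-1}$ the coordinates of $y_r$ are $H^r,H^{r-1},\ldots,1$. By choosing the first $r+1$ digits of $s\in[0,1]$ in base $H$, we can prescribe all coordinates of $sy_r$ modulo $1$ to within $1/H$. Moreover $|y_r|T^{-c}=O(1/H)$. So whenever $u$ satisfies (i), every vector of $\bR^{r+1}$ is congruent modulo $\bZ^{r+1}$ to one of the form
\begin{equation}\label{eq:thin}
 \beta\frac u{|u|}+O(1/H),\qquad0\leq\beta\leq|y_r|\ll T^{1/10}.
\end{equation}

\medskip\noindent
\emph{Lifting $Q$.} The map $\pi$ is surjective, and its kernel is generated by a moderate vector $g$. Choose $\widetilde Q\in\Sym\bZ^{r+1}$ with $\pi\widetilde Q\pi^t=Q$. Then
\[
 \widetilde Q=uu^t+S+gz^t+zg^t
\]
for some $z\in\bR^{r+1}$. Changing the lift, we may translate $z$ by any integral vector, and hence assume that it has the form \eqref{eq:thin}. Put $u'=u+\beta g/|u|$ and $S'=\widetilde Q-u'u'^t$. Then $u'-u$ and $S'-S$ are negligible, so $u'$ and $S'$ again satisfy (i) and (ii). We may therefore assume that $\widetilde Q=uu^t+S$ is integral. It suffices to show that $\widetilde Q$ is attainable from $(f_0;f_1,\ldots,f_r)$.

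\medskip\noindent
\emph{A lacunary sum of squares.} Consider the inner product on $\bR^{r+1}$ with Gram matrix $\widetilde Q^{-1}$. Its identity tensor is $\widetilde Q$, and its unit ball is the image of the standard unit ball of $\bR\oplus\bR^{r+1}$ under $(a,z)\mapsto au+S^{1/2}z$. In this metric the vectors \eqref{eq:thin} have negligible length, so that $\bZ^{r+1}$ is $\delta$-fine for a negligible $\delta$.

Let $s\geq r+2$ be the number of squares given by Proposition~\ref{prop:squares} in dimension $r+1$. Let $(a_1,\ldots,a_s)$ be the unit vector with $a_{l+1}=La_l>0$. Take it as the first row of an $(r+2)\times s$ matrix with orthonormal rows, and denote the columns by $(a_l,z_l)$. Then $\widetilde Q=\sum_l(a_lu+S^{1/2}z_l)^{\otimes2}$. Proposition~\ref{prop:squares} gives $x_1,\ldots,x_s\in\bZ^{r+1}$ such that
\[
 \widetilde Q=\sum_lx_l^{\otimes2},\qquad x_l=a_l'u+O(L^{-2}),
\]
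with $a_l'-a_l$ negligible and with the error measured in the standard norm. Since $1/a_l$ is moderate, we find
\[
 T^{1/4}\ll|x_l|\ll T,\qquad|x_{l+1}|\asymp L|x_l|,\qquad\dist(x_{l+1},\bR x_l)=O(1/L).
\]

\medskip\noindent
\emph{Steering.} Write $|x_1|/|y_r|=\vartheta^J$, with $H^{1/4}\leq\vartheta\leq H^{1/2}$ and $J$ a bounded positive integer. By \eqref{eq:thin}, for $0<j<J$ there is a vector $y_{r+j}\in\bZ^{r+1}$ of length $\asymp\vartheta^j|y_r|$ within $O(1/H)$ of the ray $\bR_{>0}u$. The vector $y_r$ is also within $O(1/H)$ of this ray. Consider the sequence
\[
 y_0,y_1,\ldots,y_{r+J-1},x_1,\ldots,x_s ,
\]
and from now on use the inner product of Lemma~\ref{lemma:start}. The number of terms is bounded. Each term has positive inner product with its predecessor, and is longer by a factor $\gg L$. The distance from a term to the line through its predecessor equals $1$ in the first $r$ steps, and is $O(H^{-1/2}+1/L)$ in the others. These distances add up to less than $r+2$.

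Start from the position of Lemma~\ref{lemma:start} and apply Lemma~\ref{lemma:steering} to the successive terms. The parameter $\nu$ remains $O(\log T)=o(L)$, so the hypotheses of that lemma hold at every step. A final move $\rJ(2,\emptyset)$ creates a copy of $x_s$. We have now obtained all the $x_l$ as points, and pairing each of them with a point $0$ gives $\widetilde Q$.
\end{proof}

\subsection{Arbitrary remaining eigenvalues}

\begin{proposition}\label{prop:coarse}
Fix $r\geq2$, $\eta>0$ and $0<c\leq1/10$. For all $q_2,\ldots,q_r\in[\eta,4-\eta]$ there is an orthonormal basis $t_1,\ldots,t_r$ of $\bR^r$, depending on $T$ and the $q_i$, such that every integral matrix of the form
\[
 Q=T\,t_1'^{\,\otimes2}+\sum_{i=2}^rq_i\,t_i'^{\,\otimes2},\qquad t_i'=t_i+O(T^{-c}),
\]
is attainable from $\cP_r$.
\end{proposition}

\begin{proof}
The idea is to convert the points $\pm\varepsilon_i$ into many points whose components orthogonal to $t_1$ decay geometrically. Their squares serve as digits with which to approximate $q_i$, and Proposition~\ref{prop:fine} takes care of the remainder.

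Fix $k\geq4$ with $4(k-2)/(k+1)>4-\eta$. Let $\mu\in(-1,0)$ and $\omega>1$ be the roots of $z^2=(k-1)(z+1)$. The relation $(1+\mu)(k-\mu)=1$ shows that
\begin{equation}\label{eq:mu}
 \frac1{k+1}<1+\mu<\frac1k .
\end{equation}
Choose an integer $2\leq\ell=O(\log L)$ with $|\mu|^\ell\leq L^{-6}$.

\medskip\noindent
\emph{The moves.} Apply $\rJ(2,\{-\varepsilon_1\})$ and then $\rJ(L^6,\emptyset)$, so that the leader becomes $L^6\varepsilon_1$. Next we perform one \emph{round} for each of the points $\varepsilon_2,-\varepsilon_2,\ldots,\varepsilon_r,-\varepsilon_r$, in this order. A round consists of $\ell$ moves $\rJ(k,\{x_j\})$, which follow the given point $x_0=\pm\varepsilon_i$, and of one move $\rJ(L^6,\emptyset)$. During the first $\ell$ moves, the leader $G_j=G_j^{i,\pm}$ and the point $x_j$ satisfy
\begin{equation}\label{eq:recurrence}
 G_{j+1}=kG_j-x_j,\qquad x_{j+1}=G_j-x_j .
\end{equation}
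The round leaves behind $2k-3$ copies of each of $G_0,\ldots,G_{\ell-1}$.

Let $F$ be the leader after the last round. Let $b_1$ be the unused point $\varepsilon_1$, and for $i\geq2$ let $b_i$ be one of the copies of $G_1^{i,+}$. Since $b_i+\varepsilon_i$ lies in the span of $\varepsilon_1,\ldots,\varepsilon_{i-1}$ for $i\geq 2$, the $b_i$ form a basis of $\bZ^r$. All vectors produced so far are moderate. Let $\pi$ and $v$ be as in Proposition~\ref{prop:fine}, for the exponent $c/2$.

\medskip\noindent
\emph{The basis $(t_i)$.} Let $x\mapsto\bar x$ be an endomorphism of $\bR^r$ of norm at most $1$ such that $|\overline{\pi v}|\leq1$. We claim that
\begin{equation}\label{eq:claim}
 \bar F=O(1),\qquad\bar\varepsilon_1=O(L^{-6}),\qquad\bar G_j^{i,\pm}=\pm(1+\mu)\mu^j\bar\varepsilon_i+O(L^{-6}).
\end{equation}
Indeed, by \eqref{eq:recurrence} there are, in each round, vectors $p$ and $p'$ with
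\[
 \bar x_j=\mu^jp+\omega^{j-\ell}p',\qquad\bar G_j=(1+\mu)\mu^jp+(1+\omega)\omega^{j-\ell}p' .
\]
Solving for $p$ and $p'$ in terms of $\bar x_0=\pm\bar\varepsilon_i$ and $\bar G_\ell$, we find
\[
 \bar G_j=\pm(1+\mu)\mu^j\bar\varepsilon_i+O(|\bar G_\ell|+L^{-6})\qquad(0\leq j\leq\ell).
\]
The vector $L^6G_\ell$ is the vector $G_0$ of the next round, or $F$ in the case of the last round. Put $\phi=1+|\bar F|$. Descending induction on the rounds gives $\bar G_\ell=O(\phi L^{-6})$ in every round, and finally $\bar\varepsilon_1=O(\phi L^{-6})$. In particular $\bar b_i=O(1+\phi L^{-6})$. Since $v_0F=\pi v-\sum_{i\geq1}v_ib_i$ and $v_0\gg1$, we obtain $\phi=O(1+\phi L^{-6})$. Hence $\phi=O(1)$, and \eqref{eq:claim} follows.

The identity map violates \eqref{eq:claim}, so $|\pi v|>1$. Put $t_1=\pi v/|\pi v|$, and let $\Pi$ be the orthogonal projection onto $t_1^\perp$. Then \eqref{eq:claim} holds for $\bar x=\Pi x$. In particular $t_1=\pm\varepsilon_1+O(L^{-6})$, and we can complete $t_1$ to an orthonormal basis with $t_i=\Pi\varepsilon_i+O(L^{-6})$ for $i\geq2$.

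\medskip\noindent
\emph{Approximating the $q_i$.} By \eqref{eq:mu} we have $\mu^2>1/2$ and
\[
 (2k-4)\sum_{j\geq0}4(1+\mu)^2\mu^{2j}=4(2k-4)\frac{1+\mu}{1-\mu}>\frac{4(k-2)}{k+1}>4-\eta .
\]
The greedy algorithm therefore gives integers $0\leq m_{ij}\leq2k-4$ with
\[
 \sum_{0\leq j<\ell}m_{ij}\cdot4(1+\mu)^2\mu^{2j}=q_i-L^{-4}+O(L^{-6}).
\]
Set aside $m_{ij}$ pairs of points $(G_j^{i,+},G_j^{i,-})$, avoiding the $b_i$. They contribute the moderate integral matrix $Q_0=\sum m_{ij}(G_j^{i,+}-G_j^{i,-})^{\otimes2}$, and \eqref{eq:claim} shows that
\[
 \Pi Q_0\Pi=\sum_{i\geq2}(q_i-L^{-4})\,t_i^{\otimes2}+O(L^{-5}).
\]

\medskip\noindent
\emph{The remainder.} It remains to check that Proposition~\ref{prop:fine} applies to $Q-Q_0$. Write $Q-Q_0=T\,t_1'^{\,\otimes2}+E$. Then $E$ is moderate, and $\Pi E\Pi=L^{-4}\Pi+O(L^{-5})$.

The map $\Pi\pi\colon\bR^{r+1}\to t_1^\perp$ has norm $O(1)$. It sends $f_i$ to $(1+\mu)\mu t_i+O(L^{-6})$ for $i\geq2$, so it has a right inverse of norm $O(1)$. Hence there is a symmetric matrix $S$ with positive eigenvalues $\asymp L^{-4}$ such that $\Pi\pi S\pi^t\Pi=\Pi E\Pi$. Namely, take $S=L^{-4}$ on the kernel of $\Pi\pi$, and transport $\Pi E\Pi$ to the orthogonal complement of this kernel. It follows that
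\[
 E=\pi S\pi^t+t_1z^t+zt_1^t
\]
with $z$ moderate. For $u_1=T^{1/2}t_1'+T^{-1/2}z$, the matrix $Q-Q_0-u_1u_1^t-\pi S\pi^t$ is negligible. The map $\pi$ has a moderate right inverse $\iota$, so after a negligible change in $S$ this matrix vanishes. Finally, the vector
\[
 u=\frac{T^{1/2}}{|\pi v|}\,v+\iota\big(u_1-T^{1/2}t_1\big)
\]
satisfies $\pi u=u_1$. Since $|\pi v|$ is moderate and larger than $1$, it also satisfies $T^{1/3}\ll|u|\ll T$ and $u/|u|=v+O(T^{-c/2})$. So $Q-Q_0$ is attainable from $(F;b_1,\ldots,b_r)$, and $Q$ is attainable from $\cP_r$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume $\eta\leq1$. Put $T=\tau+2$ and $r=r(m)$. The lattice $\Lambda^\vee$ is $O(T^{-c})$-fine and its dual is integral. So Proposition~\ref{prop:squares} applies to it, with error $O(T^{-c'})$ for some $0<c'\leq1/10$ depending only on $m$ and $c$.

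Let $\xi_1,\ldots,\xi_m$ be an orthonormal eigenbasis for $M$, with eigenvalues $\tau,q_2-2,\ldots,q_m-2$, and put $q_{m+1}=\cdots=q_r=2$. Let $t_1,\ldots,t_r$ be the basis given by Proposition~\ref{prop:coarse} for the exponent $c'$. Define $Y\colon\bR^r\to\bR\otimes\Lambda$ by $Yt_i=\xi_i$ for $i\leq m$ and $Yt_i=0$ for $i>m$. Then $YY^\ast=1$. By Proposition~\ref{prop:squares} there is an $X=Y+O(T^{-c'})$ with $XX^\ast=1$ and with columns $x_1,\ldots,x_r$ in $\Lambda^\vee$. Put
\[
 Q=X^\ast MX+2 .
\]
This matrix is integral, since $Mx_j\in\Lambda$ and hence $(x_i,Mx_j)\in\bZ$. For $i\leq m$ the vectors $t_i'=X^\ast\xi_i=t_i+O(T^{-c'})$ are orthonormal eigenvectors of $Q$, with eigenvalues $T,q_2,\ldots,q_m$. Their orthogonal complement, on which $Q=2$, has an orthonormal basis $t_i'=t_i+O(T^{-c'})$, $i>m$. By Proposition~\ref{prop:coarse} the matrix $Q$ is attainable from $\cP_r$, and Proposition~\ref{prop:weyl} completes the proof.
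\end{proof}

\section{Definite lattices attached to a Salem number}\label{sec:lattices}

Fix $d=2n$, a power of two $D\geq d^2$, and a compact set $C\subset U_d$ on which \eqref{eq:signs} holds with this $D$. Let $\lambda$ be a large Salem number of degree $d$ with $\theta(\lambda)\in C$. Let $R$ be the minimal polynomial of $\tau=\lambda+1/\lambda$, and let $E_0=\bQ(\tau)$. The other roots of $R$ are the numbers $\tau_j=2\cos\theta_j$.

Let $\Psi\in\bZ[t]$ be the monic polynomial of degree $D$ with $\Psi(2\cos\theta)=2\cos D\theta$. It is the minimal polynomial of $\xi=2\cos(\pi/2D)$. The field $E_1=\bQ(\xi)$ is the maximal real subfield of the cyclotomic field of conductor $4D$. Its ring of integers is $\cO=\bZ[\xi]$, and it has a single prime above $2$. By a theorem of Weber, $\cO$ has units with arbitrarily prescribed signs at the real places; see \cite{DDK}.

The sign of $R'(\tau_j)$ is $(-1)^j$. So condition \eqref{eq:signs} says precisely that
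\[
 a=\frac{\tau}{R'(\tau)\Psi(\tau)}\in E_0
\]
is totally positive. Since $C$ is compact, the norms from $E_0$ to $\bQ$ satisfy
\begin{equation}\label{eq:norms}
 |\Nm\tau|\asymp\tau,\qquad|\Nm\Psi(\tau)|\asymp\tau^D,\qquad|\Nm R'(\tau)|\asymp\tau^{2n-2}.
\end{equation}

\subsection{A cyclotomic complement}

Let $V_1=E_1^5$ and $V=E_0\oplus V_1$. Let $M$ be the endomorphism of $V$ that acts by $\tau$ on $E_0$ and by $\xi$ on $V_1$. Given a symmetric $E_1$-bilinear form $h$ on $V_1$, we equip $V$ with the orthogonal sum of the forms $\tr_{E_0/\bQ}(axy)$ and $\tr_{E_1/\bQ}h(x,y)$. Then $M$ is self-adjoint.

\begin{proposition}\label{prop:glue}
There are a totally positive definite $h$ and an integral lattice $\Lambda\subset V$ such that
\begin{enumerate}
\item $M\Lambda^\vee=\Lambda$,
\item $\Lambda\cap E_0=\Psi(\tau)\bZ[\tau]$, and the projection of $\Lambda$ to $E_0$ is $\bZ[\tau]$,
\item $|\det\Lambda|\asymp\tau$ and $|\det(\Lambda\cap V_1)|\asymp\tau^D$.
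\end{enumerate}
\end{proposition}

\begin{proof}
We first ignore positivity. By Euler's lemma, for a monic separable $P\in\bZ[t]$ the form $\tr(xy/P'(t))$ on $\bZ[t]/(P)$ is unimodular. Choose units $u,u'\in\cO^\times$ having the same signs as $R(\xi)$ and $\xi\Psi'(\xi)$, respectively. The ring $\bZ[t]/(R\Psi)$ is a lattice in $E_0\oplus E_1$, so we obtain a lattice
\[
 \Lambda_0=\bZ[t]/(R\Psi)\oplus\cO^4\subset V .
\]
Let $b$ be the orthogonal sum of Euler's form for $R\Psi$ and of the four forms $\tr(u_ixy/\Psi'(\xi))$ on $\cO$, where $(u_1,\ldots,u_4)=(u,u,u,u')$. Then $\Lambda_0$ is unimodular for $b$ and stable under $M$. The form $b(Mx,y)$ is the one associated with
\[
 h_0=\frac{\xi}{\Psi'(\xi)}\big\langle R(\xi)^{-1},u,u,u,u'\big\rangle .
\]
For this form $\Lambda_0$ is integral and satisfies (i) and (ii). Moreover $|\det\Lambda_0|=|\det M|$, and the lattice $\Lambda_0\cap V_1=R(\xi)\cO\oplus\cO^4$ has determinant $\pm\Nm_{E_1/\bQ}(\xi^5R(\xi))$. Since $\Nm_{E_1/\bQ}R(\xi)=\pm\Nm\Psi(\tau)$, property (iii) follows from \eqref{eq:norms}.

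At each real place of $E_1$ the form $h_0$ has signature $(5,0)$ or $(1,4)$. These two real forms have the same determinant and the same Hasse invariant. By the existence theorem for forms with prescribed localizations \cite[72:1]{OMeara}, there is a totally positive definite form $h$ on $V_1$ that is isomorphic to $h_0$ at all finite places. For every prime $p$ choose a $\bQ_p\otimes E_1$-linear isometry from $h_0$ to $h$. For almost all $p$ it can be chosen to preserve $\bZ_p\otimes\cO^5$, by the classification of unimodular lattices at odd primes \cite[92:1]{OMeara}. Extend these isometries by the identity on $\bQ_p\otimes E_0$. The images of the lattices $\bZ_p\otimes\Lambda_0$ are then the completions of a lattice $\Lambda\subset V$. Integrality and the properties (i)--(iii) depend only on the completions, so they hold for $\Lambda$ and $h$.
\end{proof}

\subsection{Determinants of sublattices}

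From now on $V$ carries the positive definite form of Proposition~\ref{prop:glue}.

\begin{lemma}\label{lemma:det}
Let $Z_0\subset E_0$ be a $\bQ$-subspace, and let $Z$ be $Z_0$ or $Z_0\oplus V_1$. If $Z\neq0$, then $\det(\Lambda\cap Z)\gg\tau$.
\end{lemma}

\begin{proof}
Let $\Delta\subset\bZ[\tau]$ be a subgroup of rank $j$, and let $a'\in E_0$ be totally positive. We first show that the determinant of $\tr(a'xy)$ on $\Delta$ is at least $(\Nm a')^{j/n}$. By the Cauchy--Binet formula it equals
\[
 \sum_Iw_I^2\prod_{\sigma\in I}\sigma(a'),
\]
where $I$ runs over the sets of $j$ real embeddings of $E_0$, and where the minors $w_I$ are real algebraic integers, not all zero. The Galois group permutes the terms. The geometric mean of the conjugates of a non-zero term is at least $(\Nm a')^{j/n}$, and hence so is one of the terms.

Let $j=\dim Z_0$. If $Z=Z_0$, apply this with $a'=a\Psi(\tau)^2$. By Proposition~\ref{prop:glue}(ii) and \eqref{eq:norms} we get $\det(\Lambda\cap Z)\gg\tau^{(D+3-2n)j/n}\geq\tau$.

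If $Z=Z_0\oplus V_1$, then $\det(\Lambda\cap Z)$ is the product of $\det(\Lambda\cap V_1)$ and the determinant of the projection of $\Lambda\cap Z$ to $E_0$. Taking $a'=a$, we find for $j<n$ that
\[
 \det(\Lambda\cap Z)\gg\tau^{D-(D+2n-3)j/n}\geq\tau^{D/n-2n+3}\geq\tau ,
\]
because $D\geq4n^2$. For $j=n$ we have $Z=V$ and $\det\Lambda\asymp\tau$.
\end{proof}

\subsection{Removing short vectors}

We modify $\Lambda$ at the prime $2$. Let $\Gamma$ be a Euclidean lattice and $g\in\GL(\bQ_2\otimes\Gamma)$. Define the lattice $\Gamma^g\subset\bQ\otimes\Gamma$ by
\[
 \bZ_2\otimes\Gamma^g=g^{-1}(\bZ_2\otimes\Gamma),\qquad\Gamma^g[1/2]=\Gamma[1/2].
\]
If $Z\subset\bQ\otimes\Gamma$ is a subspace of dimension $j$ and $\zeta$ generates $\bigwedge^j(\Gamma\cap Z)$, then
\begin{equation}\label{eq:covolume}
 \det(\Gamma^g\cap Z)=\det(\Gamma\cap Z)\,\|g\zeta\|^2 ,
\end{equation}
where $\|\cdot\|$ is the $2$-adic norm with unit ball $\bZ_2\otimes\bigwedge^j\Gamma$.

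\begin{theorem}[Kleinbock--Tomanov \cite{KT}]\label{thm:KT}
For all $m$, $l$ and $e$ there is an $\epsilon>0$ with the following property. Let $\Gamma$ be a Euclidean lattice of rank $m$, let $g\colon\bQ_2^l\to\GL(\bQ_2\otimes\Gamma)$ be a polynomial map of degree at most $e$, let $B\subset\bQ_2^l$ be a ball, and let $\rho>0$. Assume that
\[
 \sup_{s\in B}\det(\Gamma^{g(s)}\cap Z)\geq\rho^{2\dim Z}
\]
for every non-zero subspace $Z\subset\bQ\otimes\Gamma$. Then $\min\Gamma^{g(s)}\geq\epsilon\rho$ for some $s\in B$.
\end{theorem}

\begin{proof}
By scaling we may assume $\rho=1/2$. Apply the quantitative non-divergence theorem \cite[Thm.~8.3]{KT} with $S=\{\infty,2\}$ and a constant real component. The covolume functions occurring there are the square roots of \eqref{eq:covolume}. They are good in the sense of that paper, with constants depending only on $m$, $l$ and $e$, by \cite[Lemmas 2.1 and 2.4]{KT}. So for small $\epsilon$ the set of $s$ with $\min\Gamma^{g(s)}<\epsilon\rho$ has smaller measure than $B$.
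\end{proof}

\begin{proposition}\label{prop:minimum}
Let $m=n+5D$ be the dimension of $V$. There is an integral lattice $\Lambda'\subset V$ with $M\Lambda'^\vee=\Lambda'$ and $\min\Lambda'\gg\tau^{1/(3m)}$.
\end{proposition}

\begin{proof}
The space $\bQ_2\otimes V_1$ has dimension $5$ over the local field $\bQ_2\otimes E_1$. It therefore contains isotropic vectors $e,e'$ with $h(e,e')=1$. Let $V'$ be their orthogonal complement. For $z\in V'$ define
\[
 A_z(x)=h(x,e)z-h(x,z)e,\qquad A_z'(x)=h(x,e')z-h(x,z)e',
\]
and extend these operators by zero on $\bQ_2\otimes E_0$. They are skew-adjoint, have cube zero, and commute with $M$. So $g(z,z')=\exp(A_z)\exp(A_{z'}')$ is a polynomial map of degree at most $4$ on $V'\times V'\cong\bQ_2^{6D}$, and its values are isometries commuting with $M$. In particular every lattice $\Lambda'=\Lambda^{g(s)}$ is integral and satisfies $M\Lambda'^\vee=\Lambda'$.

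Suppose that $Z\subset V$ is a subspace for which $\det(\Lambda^{g(s)}\cap Z)$ is bounded as a function of $s$. We claim that $Z$ is as in Lemma~\ref{lemma:det}. By \eqref{eq:covolume} the polynomial $g(s)\zeta$ is bounded, hence constant. So $\bQ_2\otimes Z$ is stable under all $g(s)$, and therefore under all $A_z$ and $A_z'$. Assume that it contains a vector with non-zero component in $\bQ_2\otimes V_1$. After applying at most two operators $A_z$, this component is a non-zero multiple of $e$. The operators $A_z'$ then produce all of $V'$, and from $V'$ the operators $A_z$ and $A_z'$ produce all multiples of $e$ and $e'$. Thus $Z\subset E_0$ or $Z\supset V_1$, as claimed.

Put $\rho=\tau^{1/(3m)}$. Only finitely many non-zero subspaces $Z$ satisfy $\det(\Lambda\cap Z)<\rho^{2\dim Z}$. Since $\rho^{2m}=\tau^{2/3}$ and $\tau$ is large, none of them is as in Lemma~\ref{lemma:det}. For each of them the function $\det(\Lambda^{g(s)}\cap Z)$ is therefore unbounded. Hence Theorem~\ref{thm:KT} applies to a sufficiently large ball $B$ containing $0$.
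\end{proof}

\section{Salem numbers as dynamical degrees}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We prove the second assertion, and deduce the first from it.

\medskip\noindent
\emph{Realization.} A compact subset of $U_d$ is a finite union of compact sets on each of which \eqref{eq:signs} holds with a single $D$. So we may assume that $C$ is as in \S~\ref{sec:lattices}. Let $\lambda$ be a large Salem number of degree $d$ with $\theta(\lambda)\in C$, and let $\Lambda'$ be the lattice of Proposition~\ref{prop:minimum}. Apart from the simple eigenvalue $\tau$, the eigenvalues of $M$ are the numbers $2\cos\theta_j$ and the roots of $\Psi$. They lie in $[-2+\eta,2-\eta]$ for an $\eta>0$ depending only on $C$ and $D$. Hence Theorem~\ref{thm:B} applies, with $m=n+5D$ and $c=1/(4m)$. By Theorem~\ref{thm:uehara}, the number $\lambda$ is the dynamical degree of an automorphism of a rational surface. As there are only finitely many Salem numbers of degree $d$ below any bound, the second assertion follows.

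\medskip\noindent
\emph{The measure of $U_d$.} For $\theta$ uniformly distributed in $(0,\pi)^{n-1}$, the signs of the numbers $\cos(2^k\theta_j)$, with $k\geq1$ and $1\leq j<n$, are independent and uniformly distributed. So for almost every $\theta$, every vector of signs occurs for infinitely many $k$. Thus $U_d$ has full measure in the closed simplex $\Theta=\{0\leq\theta_1\leq\cdots\leq\theta_{n-1}\leq\pi\}$.

\medskip\noindent
\emph{Counting.} The number of Salem numbers $\lambda\leq x$ of degree $d$ is asymptotic to a positive multiple of $x^n$, by \cite{GG}. For $\theta\in\Theta$ put $R_\theta=\prod_j(t-2\cos\theta_j)$. For a closed set $\Sigma\subset\Theta$ put
\[
 \Sigma^\ast=\{-sR_\theta\mid0\leq s\leq1,\ \theta\in\Sigma\}.
\]
This is a compact subset of the $n$-dimensional space of real polynomials of degree less than $n$. Let $\lambda\leq x$ be a Salem number of degree $d$ with $\theta(\lambda)\in\Sigma$. It is determined by the integral polynomial $(t-\tau)R_{\theta(\lambda)}-t^n$, which lies at bounded distance from $x\Sigma^\ast$. Hence there are at most $(\operatorname{vol}\Sigma^\ast+o(1))\,x^n$ such $\lambda$.

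Let $C$ run through an increasing sequence of compact subsets of $U_d$ whose interiors cover $U_d$, and let $\Sigma$ be the complement in $\Theta$ of the interior of $C$. The sets $\Sigma^\ast$ decrease to $(\Theta\setminus U_d)^\ast$. This is the image of a null set under a smooth map $\bR^n\to\bR^n$, so $\operatorname{vol}\Sigma^\ast$ tends to $0$. For each $C$, all but finitely many of the Salem numbers of degree $d$ that are not realized have $\theta(\lambda)\in\Sigma$. The number of these up to $x$ is therefore $o(x^n)$.
\end{proof}

\end{document}
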